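# Mahowald's conjecture on the Moore spectrum and the generic cohomology of the Steenrod algebra

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Mahowald's 1970 conjecture describing the Adams $E_2$-term of the mod 2 Moore spectrum above a line of slope $1/5$. For the sphere, we determine the $E_2$-term above such a line up to a part of density zero, and we find its asymptotic rank. We also compute an exact localization of the cohomology of the mod 2 Steenrod algebra at every chromatic height.

## 1. Introduction

Let $A$ be the mod 2 Steenrod algebra. Write $\mathrm{Ext}(T)=\mathrm{Ext}^{s,t}_{A_*}(\mathbb F_2,T)$ and $\mathrm{Ext}=\mathrm{Ext}(\mathbb F_2)$. Put $M=H_*(S/2)$ and $Y=H_*(S/2\wedge C\eta)$.

### Previous results

Above a line of slope $1/5$, these Adams $E_2$-terms are $v_1$-periodic. At odd primes the periodic groups were computed by Miller [Mi] for the Moore spectrum and by Andrews [An] for the sphere. At the prime 2 the following was known.

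* Davis and Mahowald [DM] computed $v_1^{-1}\mathrm{Ext}(Y)$.
* Mahowald [Ma1] conjectured a formula for $v_1^{-1}\mathrm{Ext}(M)$ in 1970. Palmieri [P2] proposed a spectral sequence approach. Panchev [Pan] determined its first differential assuming an auxiliary conjecture, and left the higher differentials open.
* Burklund–Hahn–Senger [BHS] and Chang [Ch] determined the Adams $E_\infty$-term of $S/2$ in this range, without computing $E_2$.
* Beaudry, Behrens, Bhattacharya, Culver and Xu [B+] computed the periodic part of the second page of the algebraic $bo$-resolution of the sphere, and ran that spectral sequence through stem 42. They record the computation of $v_1^{-1}\mathrm{Ext}$ as open.
* Palmieri [P1] identified the whole ring $\mathrm{Ext}$ with a ring of invariants, up to nilpotents and $2^k$-th powers. To my knowledge, the only nonzero localization of $\mathrm{Ext}$ at a class of positive degree that had been computed exactly is Adams's $h_0^{-1}\mathrm{Ext}=\mathbb F_2[h_0^{\pm1}]$; compare [Be].

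### New results

Let $P=\mathbb F_2[x_1,x_2,\dots]$, graded by giving $x_i$ *weight* $2^{i+2}-5$. Let $d$ be the derivation with $dx_1=0$ and $dx_i=x_1x_{i-1}^2$ for $i>1$. Write $B(d)$ for its image and $H(d)$ for its homology. The bidegrees $(s,t)$ of $v_1$ and $h_1$ are $(1,3)$ and $(1,2)$.

**Theorem A (Mahowald's conjecture).** *Place $x_i$ in bidegree $(2,2^{i+2}+1)$. There is an isomorphism of bigraded $\mathbb F_2[h_1,v_1^{\pm4}]$-modules*
$$v_1^{-1}\mathrm{Ext}(M)\;\cong\; H(d)\otimes \frac{\mathbb F_2[v_1^{\pm4},h_1]}{(h_1^3)}\{1,v_1\}\;\;\oplus\;\; B(d)\otimes\mathbb F_2[v_1^{\pm1}].$$

The two patterns are the periodic $E_2$-terms of $bo\wedge S/2$ and $bu\wedge S/2$. By periodicity, the theorem computes $\mathrm{Ext}(M)$ itself above a line of slope $1/5$.

Let $E_0,E_1,\dots$ be the maximal elementary subgroup schemes of $\operatorname{Spec}A_*$, recalled in §2. Let $\Theta_n$ be the set of homogeneous classes in $\mathrm{Ext}$ with two properties:

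* the restriction to $E_n$ is a monomial in $h_{n+1,0},\dots,h_{n+1,n}$ with all exponents positive;
* the restriction to $E_m$ is zero for $m\ne n$.

These sets are nonempty by [P1].

**Theorem B.** *For every $n\ge0$ and every $\theta\in\Theta_n$, there is an isomorphism of bigraded rings*
$$\theta^{-1}\mathrm{Ext}\cong\mathbb F_2[h_{n+1,0}^{\pm1},\dots,h_{n+1,n}^{\pm1}]\,[\,y_{k,j}: k\ge1,\ 1\le j\le n\,].$$
*Here $|h_{i,j}|=(1,2^j(2^i-1))$ and $|y_{k,j}|=|h_{n+1+k,j}|$, except that $|y_{k,n}|=(0,2^n(2^k-1))$ for $k\le n$.*

The case $n=0$ is Adams's theorem. For $n=1$ one can take $\theta=d_0$, and the theorem extends the Mahowald–Tangora wedge [MT] to a complete computation of $d_0^{-1}\mathrm{Ext}$. A class vanishing in all these localizations is nilpotent, by [P1]. So Theorem B determines $\mathrm{Ext}$ exactly on a dense open subset of its spectrum.

For the last theorem, put $X=\sum_{i\geq1} x_iF^i$, where $Fa=a^2F$. Define a ring map
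$$\Phi:P\to P[\xi]/(\xi^4+x_1\xi),\qquad \sum\Phi(x_i)F^i=X(1+\xi X)^{-1}.$$
Let $P^\Phi=\{f:\Phi(f)=f\}$. Let $p(u)=\dim P_u$, the number of partitions of $u$ into parts $3,11,27,59,\dots$.

**Theorem C.** *There are a constant $C$ and a ring map $\rho:\mathrm{Ext}\to P^\Phi[q^{\pm1}]$, sending $\mathrm{Ext}^{s,3s+u}$ into $q^sP^\Phi_u$, with the following property. As $u\to\infty$, uniformly in $s\ge u/3+C$, the kernel and cokernel of $\rho$ in this bidegree have dimension $o(p(u))$, and*
$$\dim\mathrm{Ext}^{s,3s+u}=\left(\tfrac14+o(1)\right)p(u).$$

The condition on $s$ describes the region above a line of slope $1/5$. I do not determine the kernel and cokernel of $\rho$ exactly, so that density-zero part of the problem in [B+] remains open.

The change of rings in §3 follows an idea of Miller [Mi] and Mahowald–Ravenel–Shick [MRS]. Section 6 uses the algebraic $bo$-resolution of [Ma2, DM, B+].

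## 2. Notation and quoted results

Let $G=\operatorname{Spec}A_*$, where $A_*=\mathbb F_2[\zeta_1,\zeta_2,\dots]$ and $\psi\zeta_k=\sum\zeta_i\otimes\zeta_{k-i}^{2^i}$. Its points are the twisted power series $g=1+\sum g_iF^i$ under multiplication. We identify comodules with graded representations, so that $\mathrm{Ext}(T)=H^*(G;T)$.

The commutative normal subgroup $E_n\subset G$ has coordinate ring $\mathbb F_2[\zeta_{n+1},\zeta_{n+2},\dots]/(\zeta_i^{2^{n+1}})$. Its cohomology is
$$S_n=\mathbb F_2[h_{i,j}:i>n,\ 0\le j\le n],\qquad h_{i,j}=[\zeta_i^{2^j}].$$

A statement holds *in the periodic range* if it holds whenever $t-s\le5s-C$, for a constant $C$ that may depend on the statement. We use four published results.

**(Q1)** [Ad] $\mathrm{Ext}^{s,t}=0$ for $0<t-s<2s-3$. Thus every class in a positive stem is $h_0$-power torsion. We also use the standard relations $h_1^3=h_0^2h_2$ and $h_1^4=0$.

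**(Q2)** [Ad, AD] There is a class $v=v_1^4\in\mathrm{Ext}_{A_*}^{4,12}(M,M)$ whose restriction to the exterior algebra $\Lambda[Q_1]$ is $h_{2,0}^4\cdot\mathrm{id}$. For every finite comodule $T$, it acts bijectively on $\mathrm{Ext}(M\otimes T)$ in the periodic range. This is the Anderson–Davis vanishing line for the cone of $v$.

**(Q3)** [P1] The restriction map $\mathrm{Ext}\to(\lim_E H^*E)^G$, with $E$ ranging over the elementary subgroups, is an $F$-isomorphism. We need two consequences.

1. A class restricting to zero on every $E_n$ is nilpotent.
2. Suppose a homogeneous $f\in S_n^G$ restricts to zero on $E_n\cap E_m$ for all $m\ne n$. Then some class in $\mathrm{Ext}$ restricts to a power of $f$ on $E_n$ and to zero on every other $E_m$.

**(Q4)** [BE] The number $p(u)$ of partitions into parts from a set with greatest common divisor 1 satisfies $p(u+1)/p(u)\to1$.

## 3. Restriction to $E_n$

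Fix $n$, and write
$$E=E_n,\quad S=S_n,\quad c_j=h_{n+1,j},\quad \delta=2^{n+1}-1,\quad u=t-\delta s.$$
Then $u(c_0)=0$, and every other generator of $S$ has $u\ge1$. We write $\rho$ for restriction to $E$.

The quotient $K=G/E$ has coordinates $\gamma_k=\zeta_k$ for $k\le n$ and $\gamma_k=\zeta_k^{2^{n+1}}$ for $k>n$. It is an extension $N\to K\to K'$, where
$$\mathcal O(N)=\mathbb F_2[\zeta_1,\dots,\zeta_n]/(\zeta_i^{2^{n+1}}),\qquad \mathcal O(K')=\mathbb F_2[\zeta_i^{2^{n+1}}:i\ge1].$$

Represent a point of $\operatorname{Spec}S$ by the series $r_j=\sum_{i>n}h_{i,j}F^{i+j}$, for $0\le j\le n$. The action of $G$ is
$$(g\cdot r)_j=\Big(\sum_{l=0}^{n-j}g_l^{2^j}\,r_{j+l}\Big)g^{-1},\qquad g_0=1.\tag{1}$$
Indeed, a point $1+\epsilon$ of $E$ satisfies $F^{n+1}\epsilon=0$. The class $h_{i,j}\in H^1(E)=\mathrm{Hom}(E,\mathbb G_a)$ is the coefficient of $F^{i+j}$ in $F^j\epsilon$, and conjugation sends $\epsilon$ to $g\epsilon g^{-1}$. Formula (1) is a repackaging of the coaction in [P1]. Each $c_j$ is invariant.

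**Proposition 1.** *Let $T$ be a finite $K$-comodule that is free over $N$ and lies in degrees $\ge0$.*

*(a) $H^m(K;T\otimes S[c_0^{-1}])=0$ for $m>0$.*

*(b) The map $\rho:\mathrm{Ext}(T)\to(T\otimes S[c_0^{-1}])^K$ is bijective when $s\ge(\delta+2)u$.*

*Proof.* Freeness gives $H^m(K;T\otimes V)=H^m(K';(T\otimes V)^N)$ for every $K$-comodule $V$.

(a) Filter $S[c_0^{-1}]$ by powers of the invariant ideal $(h_{i,j}:j\ge1)$. The induced filtration of the cobar complex is finite in each degree.

On the associated graded ring $\mathrm{gr}$, formula (1) gives $r_0\mapsto r_0g^{-1}$. Write $r_0=c_0zF^{n+1}$, where $z$ is a series with constant term 1. Then $K$ acts on $z$ by translation through $K'$, so the coefficients of $z$ generate a copy of $\mathcal O(K')$.

Hence $(T\otimes\mathrm{gr})^N$ is a Hopf module over $\mathcal O(K')$. By the structure theorem for Hopf modules it is cofree, and its invariants map isomorphically to its fibre at $z=1$. This proves (a).

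(b) Use the extension spectral sequence
$$E_2^{m,k}=H^m(K;T\otimes S^k)\Longrightarrow\mathrm{Ext}^{m+k}(T).\tag{2}$$
The augmentation ideal of $\mathcal O(K')$ lies in degrees $\ge\delta+1$. So $E_2^{m,k}$ vanishes unless $m\le u$.

Suppose that $m\le u$ and $s=m+k\ge(\delta+2)u$. In internal degree $t$, the cobar complex involves only elements of $S^k$ whose $u$-degree is at most $t-\delta k=u+\delta m\le k$. Every monomial of $S[c_0^{-1}]^k$ of $u$-degree at most $k$ lies in $S$. We may therefore replace $S$ by $S[c_0^{-1}]$.

By (a), only $m=0$ contributes in this range. The range also contains the targets of all differentials leaving it, so the edge map is bijective. ∎

Nonzero comodules $T$ of this kind exist. The matrix $(g_{j-i}^{2^i})_{0\le i\le j\le n}$ defines a homomorphism $K\to SL_{n+1}$ that embeds $N$ in the $(n+1)$-st Frobenius kernel. The Steinberg module $St_{n+1}$ is injective over that kernel [J, II.10.2], hence free over $N$. It extends to $GL_{n+1}$, and the cocharacter $\mathrm{diag}(\lambda^{-2^i})$ supplies a compatible grading, which we may shift.

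## 4. Proof of Theorem B

Put $c=c_0c_1\cdots c_n$.

**Lemma 2.** *The ring $R=S[c^{-1}]^K$ is the ring displayed in Theorem B, and $S[c^{-1}]\cong\mathcal O(K)\otimes R$ as a comodule algebra.*

*Proof.* Put $a_{k,j}=h_{n+1+k,j}$, and set $c_j=0$ for $j>n$. By (1),
$$a_{k,j}(g\cdot r)=a_{k,j}+c_jg_k^{2^{n+1+j}}+c_{j+k}g_k^{2^j}+\text{lower terms}.$$
Here the lower terms involve only the $c_i$, and the $\gamma_l$ and $a_{l,i}$ with $l<k$.

For $k>n$, replace the coordinate $a_{k,0}$ by $b_k=a_{k,0}/c_0$. For $k\le n$, replace first $a_{k,n}$ and then $a_{k,0}$ by
$$a'_k=c_k^{-2^n}\big(a_{k,0}^{2^n}+c_0^{2^n}c_n^{-1}a_{k,n}\big),\qquad b_k=c_k^{-1}\big(a_{k,0}+c_0\,(a_k')^{2}\big).$$
These are invertible changes of polynomial coordinates over $\mathbb F_2[c_0^{\pm1},\dots,c_n^{\pm1}]$. Up to lower terms, $g$ translates $a'_k$ by $\gamma_k^{2^n}$. Therefore, for every $k$,
$$b_k(g\cdot r)=b_k+\gamma_k+\text{lower terms}.$$

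The equations $b_k(g\cdot r)=0$ can thus be solved successively, uniquely and polynomially, for the $\gamma_k$. So the action map
$$K\times\{b_1=b_2=\dots=0\}\to\operatorname{Spec}S[c^{-1}]$$
is an isomorphism. The remaining coordinates on this slice give the $y_{k,j}$. ∎

The class $c_n$ restricts to zero on $E_n\cap E_m$ for $m\ne n$. By (Q3), every monomial in the $c_j$ with all exponents positive has a power that lifts to $\Theta_n$. Two elements of $\Theta_n$ with the same restriction differ by a nilpotent, so they have equal $2^k$-th powers for large $k$.

It follows that each element of $\Theta_n$ divides a power of any other. Thus $\theta^{-1}\mathrm{Ext}=\Theta_n^{-1}\mathrm{Ext}$.

**Lemma 3.** *Let $T\neq0$ be a finite $K$-comodule that is free over $N$. Then*
$$\Theta_n^{-1}\mathrm{Ext}(T)\cong(T\otimes S[c^{-1}])^K.$$
*Moreover, there is a class $w\in\mathrm{Ext}(T\otimes T^*)$ whose image $\mathrm{tr}(w)$ under the evaluation map $T\otimes T^*\to\mathbb F_2$ lies in $\Theta_n$.*

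*Proof.* Choose an element of $\Theta_n$ whose $c_0$-exponent is so large that its bidegree satisfies $s>(\delta+2)u$. Multiplication by its powers carries every bidegree into the range of Proposition 1(b). This gives the isomorphism.

The isomorphism also applies to $T\otimes T^*$. By Lemma 2, the functor $(-\otimes S[c^{-1}])^K$ is exact. So $1\in R$ lifts along evaluation to some $\rho(w')/\rho(\theta_1)$ with $\theta_1\in\Theta_n$. Take $w=\theta_1w'$. ∎

We now show that $\rho:\Theta_n^{-1}\mathrm{Ext}\to R$ is bijective. Note that $\mathrm{tr}(w)$ is a unit in its source.

If $\rho(y)=0$, then $wy=0$ by Lemma 3. Hence $\mathrm{tr}(w)y=0$, and so $y=0$.

If $f\in R$, then $\rho(w)f=\rho(y')$ for some $y'\in\Theta_n^{-1}\mathrm{Ext}(T\otimes T^*)$. Hence $f=\rho(\mathrm{tr}(y')/\mathrm{tr}(w))$. This proves Theorem B. ∎

## 5. Height one

From now on $n=1$, $u=t-3s$ and $q=h_{2,0}$. Identify $M$ and $Y$ with the polynomials in $\xi=\zeta_1$ of degree at most 1 and at most 3. Then $Y\cong M\otimes\mathbb F_2\{1,\xi^2\}$, and $Y$ is free over $N$.

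The Hasse derivatives $D^{(1)},D^{(2)}$ in $\xi$ are comodule endomorphisms of $Y$, up to suspension. They commute and square to zero.

Identify $P[q^{\pm1}]$ with the ring of functions on the slice
$$r_0=qF^2,\qquad r_1=qXF^2.$$
Thus $x_i=h_{i+1,1}/q$, and the weight of $x_i$ is its $u$-degree. The generator in Theorem A has the bidegree of $q^2x_i$. Write
$$\Phi(f)=f+e_1(f)\xi+e_2(f)\xi^2+e_3(f)\xi^3.$$

**Proposition 4.** *(a) For every finite $K$-comodule $T$, the map $\rho:\mathrm{Ext}(Y\otimes T)\to(Y\otimes T\otimes S[q^{-1}])^K$ is bijective in the periodic range.*

*(b) Restriction to the slice, followed by evaluation at $\xi=0$, is an isomorphism $(Y\otimes S[q^{-1}])^K\cong P[q^{\pm1}]$. It carries $D^{(1)},D^{(2)}$ to $e_1,e_2$, and it carries $S[q^{-1}]^K$ onto $P^\Phi[q^{\pm1}]$.*

*Proof.* (a) The restriction of $v$ to $E$ is a $2\times2$ matrix over $S$, with entries of $u$-degree $0$ or $\pm1$. The only monomials of $S$ in these degrees are the powers of $q$. So $\rho(v)=q^4\cdot\mathrm{id}$ by (Q2). Now combine (Q2) with Proposition 1(b).

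(b) In the proof of Proposition 1(a), $N$ now acts trivially on $\mathrm{gr}$. Hence $(Y\otimes\mathrm{gr})^N=1\otimes\mathrm{gr}$, and its fibre at $z=1$ is $P[q^{\pm1}]$. Since the higher cohomology vanishes, taking invariants commutes with passing to the associated graded. This gives the isomorphism.

An invariant is a function $\varphi(r;\xi)$, of degree at most 3 in $\xi$, with $\varphi(g\cdot r;\xi)=\varphi(r;\xi+g_1)$. Let $f$ be its image in $P[q^{\pm1}]$.

Adjoin an element $\gamma$ with $\gamma^4=x_1\gamma$. The formulas
$$g_1=\gamma,\qquad 1+\sum g_i^4F^i=1+\gamma X$$
then define a point $g$ of $K$. By (1), it sends the point $X$ of the slice to the point $X(1+\gamma X)^{-1}$ of the slice. Hence $\varphi(X;\gamma)=f(X(1+\gamma X)^{-1})$.

The powers $1,\gamma,\gamma^2,\gamma^3$ are independent over $P$, so $\varphi(X;\xi)=\Phi(f)$. The remaining assertions follow. ∎

This recovers the computation $v^{-1}\mathrm{Ext}(Y)=P[q^{\pm1}]$ of [DM], now with the operators $e_1$ and $e_2$. The operator $e_2$ is not Mahowald's derivation: for example, $e_2(x_2^4)=x_1^{14}$. It does have the same ranks.

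**Lemma 5.** *(a) The operators $e_2$ and $d$ have the same rank in every weight. (b) We have $e_1(\ker e_2)\subset\operatorname{im}e_2$.*

*Proof.* Write $d=x_1\partial$. Only even powers of $\xi$ occur in
$$X(1+\xi X)^{-1}=X+X\xi X+X\xi X\xi X+\cdots,$$
and the coefficient of $\xi^2$ is $x_1FX$. Thus
$$f\big(X(1+\xi X)^{-1}\big)=f+\xi^2x_1\partial f+\sum_{m\ge4}\xi^mD_mf$$
for certain operators $D_m$. Each $D_m$ raises polynomial degree by at least 2, while $\partial$ raises it by exactly 1.

Reducing by $\xi^m=x_1\xi^{m-3}$ gives $e_i=x_1\varepsilon_i$ for $i=1,2$. The leading term of $\varepsilon_2$, with respect to polynomial degree, is $\partial$. The operators $e_1,e_2$ are $x_1$-linear, commute and square to zero. Since $P$ is a domain, the same holds for $\varepsilon_1,\varepsilon_2$, which lower weight by 4 and 5.

The complex $(P,\partial)$ is the Koszul complex of the regular sequence $x_1^2,x_2^2,\dots$ in $\mathbb F_2[x_1,x_2^2,x_3^2,\dots]$. Its homology is $\mathbb F_2\{1,x_1\}$. Filter $(P,\varepsilon_2)$ by polynomial degree; this filtration is finite in each weight. No differential can connect the weights 0 and 3, so
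$$\ker\varepsilon_2=\operatorname{im}\varepsilon_2\oplus\mathbb F_2\{1,x_1\}.$$
Thus $\varepsilon_2$ and $\partial$ have homology of the same dimension in every weight. By induction on weight they have the same ranks. This proves (a).

If $f\in\ker e_2=\ker\varepsilon_2$, then $\varepsilon_1f\in\ker\varepsilon_2$. Since $P_4=P_7=0$, the element $\varepsilon_1f$ has no component of weight 0 or 3. So $\varepsilon_1f\in\operatorname{im}\varepsilon_2$. Multiplying by $x_1$ gives (b). ∎

## 6. A congruence from the $bo$-resolution

Put $\mathbb M=v^{-1}\mathrm{Ext}(M)$. For fixed $u$, it agrees with $\mathrm{Ext}(M)$ when $s\gg0$. In this section and the next, we always fix $u$ and take $s$ sufficiently large.

The exact sequence
$$0\to M\to Y\xrightarrow{D^{(2)}}\Sigma^2M\to0\tag{3}$$
has connecting map $h_1$. The long exact sequence of $\mathbb F_2\to M\to\Sigma\mathbb F_2$ shows that $h_0^2$ annihilates $\mathrm{Ext}(M\otimes T)$ for every $T$. Hence so does $h_1^3$.

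Define
$$\kappa=2t-s\in\mathbb Z/4,$$
so that $\kappa(q)=1$, $\kappa(h_1)=-1$ and $\kappa(v)=0$.

**Lemma 6.** *Multiplication by $h_1$ annihilates every class in $\mathbb M$ with $\kappa=2$.*

*Proof.* By (3), it suffices to show that $\mathrm{Ext}(M)\to\mathrm{Ext}(Y)$ is injective when $\kappa=1$ and $s\gg0$.

Recall that $H_*bo=\mathbb F_2[\zeta_1^4,\zeta_2^2,\zeta_3,\dots]$, and put $I=H_*bo/\mathbb F_2$. The resolution $H_*bo\otimes I^{\otimes\bullet}$ of $\mathbb F_2$ gives a spectral sequence
$$E_1^{m,k}(T)=\mathrm{Ext}^k_{A(1)_*}(T\otimes I^{\otimes m})\Longrightarrow\mathrm{Ext}^{m+k}(T).$$

We have $E_1^{m,k}(Y)=\mathrm{Ext}^k_{\Lambda[Q_1]}(I^{\otimes m})$. This vanishes unless $m\le u$, because $I$ begins in degree 4. By (3) and $h_1^3=0$, the group $E_1^{m,k}(M)$ vanishes unless $m\le u+2$. So only bounded $m$ and large $k$ are relevant.

*Step 1: the spectral sequence for $Y$.* Since $Q_1\zeta_i=\zeta_{i-2}^4$, the $Q_1$-homology of $H_*bo$ is the exterior algebra $L=\Lambda[\zeta_2^2,\zeta_3^2,\dots]$. Modulo $Q_1$-boundaries, the $E$-coaction sends $\zeta_i^2$ to $\zeta_i^2\otimes1+1\otimes\zeta_i^2$. So $L$ is the regular comodule of the Hopf subalgebra $L\subset\mathcal O(E)$.

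Restrict to $\Lambda[Q_1]$ and evaluate at $\xi=0$. For $k>0$ this gives a chain map
$$\mathrm{Ext}^k(Y\otimes H_*bo\otimes I^{\otimes\bullet})\to q^k\,(L\otimes\bar L^{\otimes\bullet})^E,\qquad \bar L=L/\mathbb F_2.$$
It lands in the invariants because it factors through the cohomology of $E$. The counit of $L$ identifies the target with $q^k\bar L^{\otimes\bullet}$, and the composite is the change-of-rings isomorphism. So the chain map is an isomorphism.

The target computes the cohomology of $L$. Therefore
$$E_2^{*,k}(Y)=q^k\,\mathbb F_2[h_{2,1},h_{3,1},\dots].$$
In total bidegree $(s,3s+u)$ this has dimension $p(u)$. So does the abutment, by Proposition 4. Hence $E_2(Y)=E_\infty(Y)$ in our range.

A monomial in $E_2^{m,k}(Y)$ has $t\equiv3k+6m\pmod8$ and $\kappa\equiv k-m\pmod 4$. So on $E_2(Y)$ we have
$$t-k\equiv2\kappa\pmod8.\tag{4}$$

*Step 2: the $E_1$-term for $M$.* We claim that, for large $k$, $E_1^{m}(M)$ is free over $\mathbb F_2[h_1]/(h_1^3)$, and that its image in $E_1^{m}(Y)$ is the span of the classes with $t-k\equiv0,2\pmod8$.

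For $m=0$ this is the standard computation of the map
$$\mathrm{Ext}_{A(1)_*}(M)=\mathbb F_2[v,h_1]/(h_1^3)\{1,v_1\}\longrightarrow\mathrm{Ext}_{A(1)_*}(Y)=\mathbb F_2[q].$$

A map with $Q_1$-acyclic cone induces an isomorphism on $\mathrm{Ext}_{A(1)_*}(Y\otimes-)$ for large $k$. It then does so on $\mathrm{Ext}_{A(1)_*}(M\otimes-)$, because $h_1$ is nilpotent. We use two such maps to reduce to $m=0$.

Let $J=\mathbb F_2\{1,\zeta_1^2,\zeta_2\}$. For $i\ge2$, the span of $\zeta_{i-1}^4,\zeta_i^2,\zeta_{i+1}$ is an $A(1)_*$-subcomodule of $H_*bo$. It is isomorphic to $\Sigma^{2^{i+1}-4}J$, and its $Q_1$-homology is generated by $\zeta_i^2$. Multiplying these subcomodules gives a $Q_1$-homology isomorphism to $I^{\otimes m}$ from a sum of comodules $\Sigma^{8a}(\Sigma^4J)^{\otimes b}$. Only finitely many summands matter for fixed $u$.

Next, the extension
$$0\to J\to\mathbb F_2\{1,\zeta_1^2,\zeta_2,\zeta_1^2\zeta_2\}\to\Sigma^5\mathbb F_2\to0$$
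has $Q_1$-acyclic middle term, a subcomodule of $A(1)_*$. It gives a derived map $\mathbb F_2\to\Sigma^4J$ of bidegree $(1,9)$, so of stem 8, with $Q_1$-acyclic cone.

Thus for large $k$, the map $E_1^m(M)\to E_1^m(Y)$ is a sum of copies of the case $m=0$, each shifted by a multiple of 8 in the stem $t-k$. This proves the claim.

*Step 3: comparison.* Let $\mathcal C$ be the image of $E_1(M)\to E_1(Y)$. It is a direct summand of the complex $E_1(Y)$, because $d_1$ preserves $t$ and $k$. By (4), its cohomology lies in $\kappa\in\{0,1\}$.

The kernel of the map is $h_1E_1(M)$. By Step 2, it is an extension of two copies of $\mathcal C$, shifted by the degrees of $h_1$ and $h_1^2$. So its cohomology lies in $\kappa\in\{0,2,3\}$.

Therefore $E_2(M)\to E_2(Y)$ is injective when $\kappa=1$. Since $E_2(Y)=E_\infty(Y)$, the map is also injective there on $E_\infty$, and hence on the abutments. ∎

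## 7. Proof of Theorem A

The module $\mathbb M$ is a direct sum of shifted modules $\mathbb F_2[v^{\pm1},h_1]/(h_1^\ell)$ with $\ell\le3$. Call $\ell$ the *length* of the summand.

The $h_1$-Bockstein spectral sequence of (3) starts from $P[q^{\pm1}]$. Its first differential is $e_2$, by Proposition 4. A summand of length $\ell$ with generator $x$ contributes two basis elements of $P[q^{\pm1}]$ over $\mathbb F_2[v^{\pm1}]$: the image $\bar x$ of $x$, and a class $y$ projecting to $h_1^{\ell-1}x$. They are joined by the differential $d_\ell y=\bar x$.

Put $Z=\ker e_2$, $B=\operatorname{im}e_2$ and $H=Z/B$.

**Lemma 7.** *There are no summands of length 2.*

*Proof.* We first show that $d_2$ commutes with $q$.

The Bockstein spectral sequence is the hyper-Ext spectral sequence of the resolution
$$M\to Y\xrightarrow{D^{(2)}}\Sigma^2Y\xrightarrow{D^{(2)}}\Sigma^4Y\to\cdots.$$
Map this resolution to a resolution of $M$ by bounded-below injective $K$-comodules. The hyper-Ext spectral sequence of the latter is the extension spectral sequence (2) for $T=M$.

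For fixed $u$, bounded filtration $m$ and large $s$, we may replace $S$ by $S[q^{-1}]$. After tensoring with $S[q^{-1}]$, both resolutions are $K$-acyclic, by Proposition 1(a). Together with Proposition 1(b), this shows that the comparison is an isomorphism on $E_2$ in these degrees. It identifies, $q$-linearly,
$$H^0(K;M\otimes S[q^{-1}])=Z[q^{\pm1}],\qquad H^m(K;M\otimes S[q^{-1}])=H[q^{\pm1}]\quad(m>0).$$
Multiplication by $h_1$ from $m=0$ to $m=1$ is the projection $Z\to H$.

Multiplication of polynomials maps the extension $M\to M\otimes M\to\Sigma M$ to the extension (3). It is the identity on the subobject and $D^{(1)}$ on the quotient. So for $y\in Z[q^{\pm1}]$,
$$h_0y=h_1e_1(y)=0\quad\text{in }H^1(K;M\otimes S[q^{-1}]),$$
by Lemma 5(b).

The extension spectral sequence for $M$ is a module over the one for $\mathbb F_2$. In the latter, $d_2q=h_0h_1$, because the coboundary of $[\zeta_2]$ is $[\zeta_1|\zeta_1^2]$. Hence
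$$d_2(qy)=q\,d_2y+h_1h_0y=q\,d_2y.$$

By Lemma 6, no summand of length 2 has a generator with $\kappa=2$. So $d_2$ has no nonzero value with $\kappa=2$ in $H[q^{\pm1}]$. Multiplication by $q$ is injective on $H[q^{\pm1}]$ and raises $\kappa$ by 1. Therefore $d_2=0$. ∎

The generators of the summands of length 1 correspond to a basis of $B[q^{\pm1}]$. By Lemma 7, the pairs $\bar x,y$ from the summands of length 3 form a basis of $H[q^{\pm1}]$.

For a summand of length 3, apply Lemma 6 to both $x$ and $h_1x$. This gives $\kappa(x)\in\{0,1\}$. Then $\kappa(y)=\kappa(x)-2\in\{2,3\}$. So the generators of length 3 correspond exactly to a basis of the part of $H[q^{\pm1}]$ with $\kappa\in\{0,1\}$.

By Lemma 5(a), $B$ and $H$ have the same dimensions as $B(d)$ and $H(d)$ in every weight. Mahowald's generators $q^2x_i$ have $\kappa=0$. A bidegree modulo $|v|$ is determined by $u$ and $\kappa$.

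Thus the generators of length 3 have the bidegrees of $H(d)\otimes\mathbb F_2[v^{\pm1}]\{1,v_1\}$. Those of length 1 have the bidegrees of $B(d)\otimes\mathbb F_2[v_1^{\pm1}]$. This proves Theorem A. ∎

## 8. Proof of Theorem C

The map $\rho$ is restriction to $E_1$, followed by the identification $S[q^{-1}]^K=P^\Phi[q^{\pm1}]$.

Call a bigraded vector space *small* if its dimension is $o(p(u))$ as $u\to\infty$, uniformly in the periodic range. By (Q4), smallness is preserved by shifts, as well as by subquotients and extensions. Also by (Q4),
$$\dim(P/x_1)_u=p(u)-p(u-3)=o(p(u)),$$
and consequently
$$\sum_{u'\le u}\dim\big(P/(x_1,x_2)\big)_{u'}=\sum_{i=0}^{10}\dim(P/x_1)_{u-i}=o(p(u)).\tag{5}$$

Since $\Phi(x_1)=x_1$, the quotient $P^\Phi/x_1^b$ embeds in $P/x_1^b$. So $P^\Phi[q^{\pm1}]/x_1^b$ is small for every fixed $b$.

### The dimension of the invariants

Put $f(u)=\dim P^\Phi_u$. Filter $P$ by the degree in $\xi$ of the image under $\Phi$. By Proposition 4(b), the leading coefficient of that image is invariant. So the four filtration quotients are ideals of $P^\Phi$, shifted in weight by $0,1,2,3$.

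We have
$$\Phi(x_2^2)=x_2^2+x_1^7\xi,\qquad\Phi(x_2)=x_2+x_1^3\xi^2,\qquad\Phi(x_2^3)=\cdots+x_1^{10}\xi^3.$$
So each of these ideals contains $x_1^{10}$. Therefore, up to errors $o(p(u))$,
$$p(u)=f(u)+f(u-1)+f(u-2)+f(u-3),\qquad f(u)=f(u-3).$$
Subtract the first equation for $u$ from that for $u+1$, and use the second. This gives $f(u+1)=f(u)+o(p(u))$. Hence $f(u)=(\frac14+o(1))p(u)$.

### The cokernel

Lemma 3 gives $w\in\mathrm{Ext}(Y\otimes Y^*)$ with $\theta=\mathrm{tr}(w)\in\Theta_1$. Write $\rho(\theta)=q^ax_1^b$.

Repeat the argument at the end of §4, using Proposition 4(a) for $Y\otimes Y^*$. In the periodic range it gives
$$\theta\cdot\ker\rho=0,\qquad x_1^bP^\Phi[q^{\pm1}]\subset\operatorname{im}\rho.$$
So the cokernel of $\rho$ is small.

### The kernel

Let $W$ be the cone of $\theta$ in the derived category of comodules. The kernel of $\theta$ on $\mathrm{Ext}$ is a shifted quotient of $\mathrm{Ext}(W)$. It therefore suffices to show that $\mathrm{Ext}(W)$ is small.

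By (1), $G$ acts by
$$h_{3,0}\mapsto h_{3,0}+g_1h_{2,1}+g_1^4h_{2,0},\qquad h_{3,1}\mapsto h_{3,1}+g_1^8h_{2,1}.$$
So Palmieri's element
$$h_{2,0}^8h_{3,1}^4+h_{3,0}^8h_{2,1}^4+h_{2,1}^{11}h_{3,1}$$
is invariant. It vanishes on $E_1\cap E_m$ for $m\ne1$. By (Q3), there is a class $\theta'\in\mathrm{Ext}$ with
$$\rho(\theta')=q^{12e}(x_2^4+x_1^{11}x_2)^e$$
for some $e\geq1$. Let $W'$ be the cone of $\theta'$ acting on $W$.

The sequence $\rho(\theta),\rho(\theta')$ is regular in $P[q^{\pm1}]$. By Proposition 4, in the periodic range,
$$\mathrm{Ext}(Y\otimes W)=P[q^{\pm1}]/(x_1^b),\qquad\mathrm{Ext}(Y\otimes W')=P[q^{\pm1}]/(x_1^b,\rho(\theta')).$$
The first group is small. The second has dimension $p'(u)=\dim(P/(x_1^b,x_2^{4e}))_u$, and (5) gives $\sum_{u'\le u}p'(u')=o(p(u))$.

For any $U$, the kernel of $h_1$ on $\mathrm{Ext}(M\otimes U)$ is a shifted quotient of $\mathrm{Ext}(Y\otimes U)$, and $h_1$ is nilpotent. Likewise, the kernel of $h_0$ on $\mathrm{Ext}(U)$ is a shifted quotient of $\mathrm{Ext}(M\otimes U)$. This has two consequences.

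1. The kernel of $h_0$ on $\mathrm{Ext}(W)$ is small.
2. In the periodic range, the kernel of $h_0$ on $\mathrm{Ext}(W')$ has dimension at most $\sum_{i=0}^3p'(u+i)$.

By (Q1), $\mathrm{Ext}(W')$ is $h_0$-power torsion in all large stems. Multiplication by $h_0$ sends $(s,u)$ to $(s+1,u-2)$, so it preserves the periodic range. Filtering by the kernels of the powers of $h_0$ gives, for large $u$,
$$\dim\mathrm{Ext}^{s,3s+u}(W')\le\sum_{j\ge0}\sum_{i=0}^3p'(u-2j+i)=o(p(u)).$$
So $\mathrm{Ext}(W')$ is small. Hence the kernel of $\theta'$ on $\mathrm{Ext}(W)$ is small.

By (Q1), there is a fixed $r$ with $h_0^r\theta'=0$. The image of $h_0^r$ on $\mathrm{Ext}(W)$ lies in the kernel of $\theta'$, so it is small. The kernel of $h_0^r$ is small by consequence 1. Therefore $\mathrm{Ext}(W)$ is small, which proves Theorem C. ∎
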